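\documentclass[letterpaper, reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Three--rich lines and cubic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a large set of $n$ points in $\CC^d$ spans $\delta n^2$ three--rich lines, then it contains a large triangular grid, which lies on a plane cubic curve. This proves a conjecture of Elekes and Szab\'o, and a conjecture of Elekes on sets that determine few directions.
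\end{abstract}

\section{Introduction}
This paper studies point sets that span quadratically many rich lines. For a finite set $\pts\subset\CC^d$, let $\lines_r(\pts)$ be the set of lines containing at least $r$ points of $\pts$. Dvir and Gopi \cite{DG} showed that a set with many $r$--rich lines has a large subset in a hyperplane. Their estimate was sharpened by Hablicsek and Scherr \cite{HS} over $\RR$, and by Zahl \cite{Z} over $\CC$.

\begin{theorem}[Zahl]
Let $\pts\subset\CC^d$ have $n$ points, and let $\epsilon>0$, $\alpha\geq1$, $r\geq 2$. If $|\lines_r(\pts)|>C_{d,\epsilon}\,\alpha\, n^{2+\epsilon}/r^{d+1}$, then some hyperplane contains at least $c_{d,\epsilon}\,\alpha\, n^{1+\epsilon}/r^{d-1}$ points of $\pts$.
\end{theorem}

When $r$ is bounded, this theorem is vacuous for large $n$, and estimates of Szemer\'edi--Trotter type (such as Lewko's recent theorem \cite{Lewko}) reduce to the trivial bound $O(n^2)$. For $r=3$ the trivial bound is attained by two quite different kinds of sets: integer boxes, and arithmetic progressions in the group of a plane cubic curve. Throughout, conics and cubics are allowed to be reducible, so both kinds of sets have many points on a cubic. Elekes and Szab\'o \cite{ES} conjectured that this is unavoidable.

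\begin{conjecture}[Elekes, Szab\'o]\label{ESConj}
If $\pts\subset\RR^2$ has $n\geq n_0(\delta)$ points and $|\lines_3(\pts)|\geq\delta n^2$, then ten points of $\pts$ lie on a cubic.
\end{conjecture}

Any nine points lie on a cubic, so this is the weakest non-trivial statement of its type. Elekes \cite{E3} had earlier made a similar conjecture about directions.

\begin{conjecture}[Elekes]\label{EConj}
If $\pts\subset\RR^2$ has $n\geq n_0(K,m)$ points and determines at most $Kn$ directions, then $m$ points of $\pts$ lie on a conic.
\end{conjecture}

To our knowledge both conjectures were open, the second even for $m=6$. Earlier work finds the cubic under an additional hypothesis. Elekes and Szab\'o assumed that the points already lie on a curve of bounded degree; see \cite{RSZ} for a quantitative version over $\CC$.

\begin{theorem}[Elekes, Szab\'o]
If $n\geq n_0(\delta,D)$ points on an irreducible real plane curve of degree at most $D$ span $\delta n^2$ three--rich lines, then the curve is a cubic.
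\end{theorem}

Green and Tao \cite{GT} assumed instead that a set of $n$ points in $\RR^2$ spans only $O(n)$ lines with exactly two points. They showed that all but $O(1)$ of the points then lie on a cubic. In this paper we remove these additional hypotheses, and we work over $\CC$ in any dimension.

\subsection{Statement of the theorem}
A \emph{grid of order $m$} consists of distinct points $a_i,b_i,c_i$ $(|i|\leq m)$ such that $a_i,b_j,c_k$ are collinear whenever $i+j+k=0$, and such that the resulting lines are distinct. These are essentially the cantilevers of \cite{ES} and the triangular grids of \cite{GT}.

\begin{theorem}\label{mainThm}
For all $\delta>0$ and $m\geq1$ there is an $n_0$ with the following property. If $\pts\subset\CC^d$ has $n\geq n_0$ points and $|\lines_3(\pts)|\geq\delta n^2$, then $\pts$ contains a grid of order $m$.
\end{theorem}

\begin{corollary}\label{mainCor}
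If $\pts\subset\CC^d$ has $n\geq n_0(\delta,m)$ points and $|\lines_3(\pts)|\geq\delta n^2$, then $m$ points of $\pts$ lie on a plane cubic. In particular, Conjecture \ref{ESConj} is true.
\end{corollary}
\begin{proof}
We check, as in \cite{ES,GT}, that a grid of order at least two lies on a plane cubic. The plane spanned by $a_0,b_0,a_1$ contains $c_0,c_{-1},b_{-1},b_1,c_1,a_{-1}$ in turn. Every other point is collinear with two points whose indices are smaller in absolute value, so the grid is planar.

If $i+j+k=0$, consider the nine points $a_{i+s},b_{j+s},c_{k+s}$ with $|s|\leq1$. They form the intersection of two triples of lines, given by the even and the odd permutations of $(-1,0,1)$. By Chasles's theorem, a cubic through eight of them contains the ninth. For $(i,j,k)=(0,0,0)$ the nine points lie on a pencil of cubics; choose a member containing $a_2$. Using the permutations of $(1,-1,0)$ as $(i,j,k)$, we see that it contains $b_{-2},c_{-2},b_2,c_2,a_{-2}$ in turn. If it contains all points with index in $[-t,t]$, where $t\geq2$, then taking $i=\pm t$ and $|j|,|k|<t$ shows that it contains $a_{\pm(t+1)}$. The same holds for the other two letters.
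\end{proof}

We will deduce Conjecture \ref{EConj} in the next subsection. Our proof uses compactness and gives no explicit value of $n_0$. It also leaves open the stronger assertion that a positive proportion of $\pts$ lies on a cubic when no line contains more than $O(1)$ points.

\subsection{Initial reductions}
Fix a non-principal ultrafilter. From now on, sets, maps and numbers are ultralimits of sequences of ordinary ones, unless they are called \emph{standard}. In particular, ``complex'' coordinates lie in the ultrapower of $\CC$. The symbol $\Qbar$ always denotes the standard algebraic numbers. We write $X\lesssim Y$ if $X/Y$ is bounded by a standard number, $X\sim Y$ if $X\lesssim Y\lesssim X$, and $X\ll Y$ if $X/Y$ is infinitesimal. We use two basic facts \cite{Gold}.
\begin{itemize}
\item \emph{Saturation.} A set covered by countably many sets is covered by finitely many of them. Hence a set of integers that contains arbitrarily large standard integers contains an unbounded one.
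\item \emph{Loeb measure.} Normalized counting measure extends to a countably additive measure, which obeys Fubini's theorem. Conditions involving $\lesssim$ and $\ll$ are measurable. A condition that holds with positive measure holds on a set containing a positive (that is, $\gtrsim1$) proportion of the elements.
\end{itemize}

A \emph{system} $H$ consists of disjoint finite classes $A,B,C$ and a set $E\subset A\times B\times C$ of triples, any two of which share at most one vertex. We write $n$ for the number of vertices. The system is \emph{dense} if $n$ is unbounded and $|E|\gtrsim n^2$. A subset of $E$ is regarded as a system on the vertices that it uses, so a dense subsystem may be much smaller than $H$. By repeatedly deleting vertices of small degree from a dense system, we can keep a positive proportion of the triples and make all degrees $\gtrsim n$.

A \emph{realization} is an injective map from the vertices to a projective plane, under which each triple is collinear and different triples span different lines. Fix a standard $m$. A system \emph{contains a grid} if it has distinct vertices $a_i,b_i,c_i$ $(|i|\leq m)$ with $(a_i,b_j,c_k)\in E$ whenever $i+j+k=0$. A system is \emph{bad} if it is dense and contains no grid. Dense subsystems of a bad system are bad.

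\begin{lemma}\label{mainLem}
No bad system has a complex realization.
\end{lemma}

To obtain Theorem \ref{mainThm}, take a sequence of counterexamples with $n\to\infty$. Choose three points on each rich line, and partition the points into three classes so that at least $2/9$ of the chosen triples meet all three. Project generically to a plane. The ultralimit contradicts Lemma \ref{mainLem}.

\begin{corollary}
Conjecture \ref{EConj} is true, in $\CC^2$ as well as in $\RR^2$.
\end{corollary}
\begin{proof}
A counterexample has no $m$ collinear points, so it spans at least $n^2/m^2$ lines. Choose two points on each of them. Split $\pts$ into classes $A,B$ that separate at least half of these pairs, and let $C$ be the set of directions, viewed as points at infinity. For large $n$, Lemma \ref{mainLem} gives a grid, which lies on a cubic. This cubic contains the line at infinity, and the residual conic contains the points $a_i,b_i$.
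\end{proof}

\subsection{Main proof ideas}
If the triples of a dense system are solutions of $x+y+z=0$ in a vector space, then additive combinatorics provides a grid. We will find such a description for a hypothetical bad system. We first choose a bad system in which as many classes as possible are collinear.

In Step 1 we show that such a system cannot degenerate. If a non-collinear class were concentrated near a point, or lay on a curve of bounded degree, then by rescaling a thin strip we could make that class collinear.

In Step 2 we show that a large part of the system is rigid, in the sense that the linear relations on its triples cannot be deformed. A deformation over a curve forces many pairs of points to collide. We bound the heights of the points by the number of collisions, using a version of the design matrix method that underlies \cite{DG}. A degree reduction argument, in the spirit of Guth and Katz \cite{GK}, then places many points on a curve of bounded degree. This contradicts Step 1.

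In Step 3 we apply rigidity to thin strips. It implies that the pieces of the system of a given bounded size take only finitely many shapes, all defined over one number field. We show that many of these pieces determine the same lattice at every prime outside a fixed finite set. The coefficients of the relations are then $S$--units. Step 1, applied at each place of $S$, reduces them to finitely many values, and this gives the additive description.

\section{Preliminaries}
\subsection{Additive systems}
The following argument is well known; compare \cite{NST}.

\begin{lemma}\label{additive}
Let $H$ be dense. Suppose $\phi$ maps the vertices to $\CC^3$, is injective on each class, and satisfies $\phi(a)+\phi(b)+\phi(c)=0$ on every triple. Then $H$ contains a grid.
\end{lemma}
\begin{proof}
The triples give $\gtrsim n^2$ pairs $(\phi(a),\phi(b))$ with at most $n$ different sums. Apply the Balog--Szemer\'edi theorem, in the form of Laczkovich and Ruzsa \cite{LR}, and Freiman's theorem (see \cite{TV}). They show that $\gtrsim n^2$ of these pairs lie in $Q\times Q$, where $Q$ is a proper generalized arithmetic progression of bounded dimension and size $O(n)$.

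Cut $Q$ into progressions along its longest side. This cuts $Q\times Q$ into squares of unbounded side length, and our pairs have positive density in one of them. By the multidimensional Szemer\'edi theorem \cite{FK}, they include all the pairs $(x+iw,y+jw)$, $|i|,|j|\leq m$, for some $x,y$ and $w\neq0$. The third vertex of the corresponding triple depends only on $i+j$, and determines it.
\end{proof}

\begin{lemma}\label{twoLines}
In a complex realization of a bad system, at most one class is collinear.
\end{lemma}
\begin{proof}
Suppose $A$ and $B$ lie on lines, which must be different. Discard $O(n)$ triples so that no vertex is at their intersection and no vertex of $C$ is on either line. Choose coordinates $x,y$ on the two lines with the intersection at infinity. Projection from $c\in C$ is then a map $y=\lambda_cx+\mu_c$ with $\lambda_c\neq0$, and this map determines $c$.

A theorem of Elekes \cite{E1} (see \cite{PRRW} for the complex case) says that if $\gtrsim n$ lines each contain $\gtrsim n$ points of an $n\times n$ Cartesian product, then $\gtrsim n$ of them are parallel or concurrent. So on a positive proportion of the triples we have either $y_b=\lambda x_a+\mu_c$ or $y_b-y_0=\lambda_c(x_a-x_0)\neq0$. In the second case, take logarithms and pigeonhole the multiple of $2\pi i$. Both cases contradict Lemma \ref{additive}.
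\end{proof}

If some bad system has a complex realization with a collinear class, we call a realization \emph{extremal} when $A$ is collinear. If there is no such system, we call every realization extremal. Thus if Lemma \ref{mainLem} fails, then some bad system has an extremal complex realization. Moreover,
\begin{equation}\label{extremal}
\text{in an extremal complex realization of a bad system, neither $B$ nor $C$ is collinear.}
\end{equation}

\subsection{Linear algebra}
Consider a realization over a field $F$, and represent the vertices by vectors $u_p\in F^3$. Each triple satisfies a relation $\alpha u_a+\beta u_b+\gamma u_c=0$, unique up to a scalar, with $\alpha\beta\gamma\neq0$. Let $U(H)$ be the vector space generated by symbols $u_p$ subject only to these relations. It maps to $F^3$, so in $U(H)$ the vertices are projectively distinct and different triples span different planes.

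The coefficients label the edges of the vertex--triple incidence graph. The \emph{holonomy} of a cycle in this graph is the alternating product of its labels. It is unchanged when we rescale the vectors or the relations. By normalizing the labels on a spanning forest, we can put all the coefficients in the field generated by the holonomies.

The next lemma is a variant of the rank bounds for design matrices in \cite{DSW,DGOS}.

\begin{lemma}\label{rank}
Let $V$ be a finite-dimensional complex vector space, spanned by subspaces $W_p$ indexed by the vertices of a system. Suppose that for every quotient $\bar V$ of $V$ and every vertex $p$, the images of these subspaces satisfy
\[
\sum_{\text{triples }\{p,q,s\}}\dim\big(\bar W_p\cap(\bar W_q+\bar W_s)\big)\geq k\dim\bar W_p .
\]
Then $\dim V\leq\frac3k\sum_p\dim W_p$.
\end{lemma}
\begin{proof}
Choose a non-zero quotient that minimizes $\mu=\sum_p\dim\bar W_p/\dim\bar V$, and has least dimension subject to this. Every proper non-zero quotient of $\bar V$ has a strictly larger ratio. Under this condition $\bar V$ has an inner product for which the orthogonal projections $\pi_p$ onto $\bar W_p$ satisfy $\sum_p\pi_p=\mu\,\mathrm{Id}$ (see \cite{King}, or \cite{BCCT} for the real analogue). Hence $\sum_{p,q}\tr\pi_p\pi_q=\mu\sum_p\dim\bar W_p$, and all the terms are non-negative.

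For a triple $\tau$, form the Gram matrix of the union of orthonormal bases of its three subspaces. If its kernel has dimension $r_\tau$, then its off-diagonal part has the eigenvalue $-1$ with multiplicity $r_\tau$. So $\sum_{p\neq q\in\tau}\tr\pi_p\pi_q\geq r_\tau$. No pair lies in two triples, and $3\sum r_\tau\geq k\sum\dim\bar W_p$. Thus $\mu\geq k/3$, and the ratio for $V$ itself is at least $\mu$.
\end{proof}

Taking $W_p=\CC u_p$, we see that $\dim U(H)$ is bounded if all degrees are $\gtrsim n$. The same holds over any field that embeds in $\CC$.

\subsection{Strips and cells}\label{strips}
A \emph{chart} is a choice of affine coordinates $(x,y)$ in which all vertices are finite and have different $x$--coordinates. A complex chart is \emph{narrow} if the $x$--coordinates of $A,B,C$ are within $10^{-3}$ of $-1,0,1$ respectively. In this subsection $H$ is a dense system in a narrow chart.

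We identify a line with a function $\ell(x)=sx+t$, and a triple with its line. Put $\|\ell\|=2(|s|^2+|t|^2)^{1/2}$. Let $E(\tau,\rho)$ be the set of triples within distance $\rho$ of $\tau$, and let $T(\tau,\rho)=|E(\tau,\rho)|$. Let $N(\tau,\rho)$ be the number of vertices in the strip $|y-\tau(x)|\leq\rho$. The vertices of $E(\tau,\rho)$ lie in this strip, so $T\leq N^2$. Conversely,
\begin{equation}\label{twoPoints}
\text{a line through two points of the strip from different classes is within $10\rho$ of $\tau$.}
\end{equation}
We use the \emph{maximal inequality} that follows from the Besicovitch covering theorem \cite{Mat}. If $\mu,\nu$ are finite measures on the space of lines, then outside a set of $\mu$--measure $O(\|\nu\|/\lambda)$, every ball $Q$ centered at the given line satisfies $\nu(Q)\leq\lambda\mu(Q)$.

\begin{lemma}\label{regular}
There is a standard $\Lambda$ such that a positive proportion of the triples satisfy
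\begin{equation}\label{regEq}
N(\tau,2\rho)^2\leq\Lambda\, T(\tau,\rho)\quad\text{for all }\rho>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $G\subset E$ have positive proportion. For each vertex $p$, apply the maximal inequality with $\mu$ counting the triples of $G$ through $p$, and $\nu$ counting the lines from $p$ to the vertices of the other classes. Apply it once more with $\mu$ counting $E$, and $\nu$ counting the lines through all pairs from different classes. By \eqref{twoPoints} we obtain $G^*\subset G$ with $|G^*|\geq|G|/2$ such that, for all $\tau\in G^*$, $p\in\tau$ and $\rho>0$,
\[
N_X(\tau,\rho)\lesssim|\{\sigma\in G\cap E(\tau,10\rho)\colon p\in\sigma\}|\quad(p\notin X),\qquad
N_A(\tau,\rho)N_B(\tau,\rho)\lesssim T(\tau,10\rho).
\]
Here $N_X$ counts only the vertices of the class $X$. The first inequality implies that $N(\tau,\rho)\lesssim N_X(\tau,10\rho)$ for each class $X$.

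Let $\tau=(a,b,c)\in(E^*)^*$. Since $N(\tau,2\rho)\lesssim N_B(\tau,20\rho)$, there are $\gtrsim N(\tau,2\rho)$ triples of $E^*$ through $a$ in $E(\tau,200\rho)$. A positive proportion of these lie within $\rho/100$ of one of them, say $\sigma$. Hence $N_A(\sigma,\rho/10)\gtrsim N(\sigma,\rho/100)\gtrsim N(\tau,2\rho)$. The lines $\sigma$ and $\tau$ meet at $a$, so they differ by at most $\rho/5$ above every point of $A$. Therefore $N(\tau,\rho)\gtrsim N(\tau,2\rho)$. Finally,
\[
T(\tau,\rho)\gtrsim N_A(\tau,\rho/10)N_B(\tau,\rho/10)\gtrsim N(\tau,\rho/100)^2\gtrsim N(\tau,2\rho)^2.\qedhere
\]
\end{proof}

Fix $\Lambda$, and call $\tau$ \emph{regular} if \eqref{regEq} holds. Then $T(\tau,\rho)\sim N(\tau,\rho)^2$, and both quantities change by a bounded factor when $\rho$ does. For regular $\tau$ and $2\leq M\leq|E|$, let $r_M(\tau)$ be the least radius with $T\geq M$. The \emph{cell} $E_M(\tau)=E(\tau,r_M(\tau))$ has $\sim M$ triples and $\sim\sqrt M$ vertices. For $G\subset E$ we write $G(\tau,\rho)=G\cap E(\tau,\rho)$ and $G_M(\tau)=G\cap E_M(\tau)$.

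A set $G$ of regular triples is \emph{thick} if it is contained in a cell of unbounded size and forms a positive proportion of that cell. A thick set is a dense system. If the cell is $E(\tau_0,\rho_0)$, apply the maximal inequality to $G$ and $E(\tau_0,2\rho_0)$. We find an unbounded $\omega$ such that at least nine tenths of the $\tau\in G$ satisfy
\begin{equation}\label{center}
|G(\tau,\rho)|\gtrsim T(\tau,\rho)\quad\text{whenever }T(\tau,\rho)\leq\omega,
\end{equation}
with a uniform constant. We call these triples the \emph{centers} of $G$.

\section{Proof of Lemma \ref{mainLem}, Step 1: Degenerations}
We first show that narrow charts exist. For use in Step 3 we allow any local field.

\begin{lemma}\label{separate}
Let $\FF$ be a standard local field of characteristic zero, and let $H$ be a bad system realized over the ultrapower of $\FF$, in a chart. There are a dense subsystem and a projective transformation, acting on $x$ by a M\"obius map, after which $|x_p|\lesssim1$ and $|x_p-x_q|\gtrsim1$ for any two vertices $p,q$ of a triple. If $\FF=\CC$, the new chart can be made narrow.
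\end{lemma}
\begin{proof}
We pass freely to positive proportions of the triples. The last sentence follows from the rest by pigeonholing and a further M\"obius map.

After renaming the classes, we may assume that $|x_b-x_c|$ is the smallest of the three distances in every triple. Order the triples through each $b$ by this distance. Averaging then gives a vertex $c_*$ with $|x_b-x_{c_*}|\leq|x_b-x_c|$ for a positive proportion of the triples. Translate $x_{c_*}$ to $0$. Exchanging $B$ and $C$ if necessary, we may assume that
\[
|x_c|\leq|x_b|\sim|x_b-x_c|
\]
on every triple, and that all degrees are $\gtrsim n$.

Suppose first that $|x_b|\sim\rho$ for some $\rho$ and $\gtrsim n$ vertices $b$. After dividing $x$ by $\rho$, the three $x$--coordinates of each of their triples are at chordal distance $\gtrsim1$ from each other. One of $0,1,2,3$ is at chordal distance $\gtrsim1$ from a positive proportion of these triples. We send it to infinity and are done.

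So suppose that
\begin{equation}\label{diffuse}
\text{for every $\rho$, the vertices $b$ with $|x_b|\sim\rho$ form a null set.}
\end{equation}
By Fubini's theorem, we may then assume that $|x_c|\ll|x_b|\ll|x_a|$ on every triple. There are $\gtrsim n^5$ quadruples $(\tau,\tau',\tau_1,\tau_2)$ of distinct triples through a common $b$ whose slopes satisfy $|s_1-s|,|s_2-s|\leq\rho$, where $\rho=|s'-s|$. Let $a_0$ be the $A$--vertex of $\tau_1$ and $c_0$ the $C$--vertex of $\tau_2$. The line $a_0c_0$ differs from $\tau$ by $O(\rho)$ in slope and by $O(\rho|x_b|)$ in intercept.

Fix $(a_0,c_0)$ so that $\gtrsim n^3$ pairs $(\tau,\tau')$ remain, and subtract the line $a_0c_0$ from $y$. For these pairs the slopes are $O(\rho)$ and differ by $\rho$, while the intercepts $t,t'$ are $O(\rho|x_b|)$ and differ by $\rho|x_b|$. On $\tau$ we have $y_a/x_a=s+o(\rho)$ and $y_c=t+o(\rho|x_b|)$, and likewise on $\tau'$. So some $a$ and some $c$ in $\tau\cup\tau'$ satisfy
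\begin{equation}\label{multRel}
|y_c|\sim|x_b|\,|y_a/x_a|\neq0.
\end{equation}
If they came from different triples for $\gtrsim n^3$ pairs, then fixing $a$ and $c$ would contradict \eqref{diffuse}. Hence \eqref{multRel} holds on a positive proportion of the triples.

Take integer parts of logarithms and pigeonhole. We get an integer-valued function $\phi$ with $\phi(b)=\lfloor\log|x_b|\rfloor$ and $\phi(a)+\phi(b)+\phi(c)=0$. Let $A_i,B_j,C_k$ be its level sets, and call the set of triples in $A_i\times B_j\times C_k$ a fiber. The sum of $|A_i||B_j|+|B_j||C_k|+|A_i||C_k|$ over the fibers is at most $n^2$. So a positive proportion of the triples lie in fibers whose size is comparable to this quantity, and in such a fiber $|A_i|\sim|B_j|\sim|C_k|$. If all these fibers were bounded, then keeping one random vertex of each level set would contradict Lemma \ref{additive}. So one of them is a dense system, and the first case applies to it.
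\end{proof}

Next we show that three collinear random points cannot be nearly pairwise independent. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. All objects in the following lemma are standard.

\begin{lemma}\label{loss}
Let $\ell$ be a random complex line and let $a,b,c$ be random points on it, all finitely supported. Suppose $x_a,x_b,x_c$ are within $10^{-3}$ of $-1,0,1$. Let $1-q$ be the largest probability of a single line. Then
\[
\mathbf I(a;b)+\mathbf I(b;c)+\mathbf I(a;c)\gtrsim q,
\]
with an absolute constant.
\end{lemma}
\begin{proof}
Suppose $q\leq0.01$, and let $\ell_0$ be the likeliest line. If $\ell\neq\ell_0$, then at least two of the points are off $\ell_0$. So for some pair, the event that both are off $\ell_0$ has probability at least $q/3$. Under the product of the marginals it has probability at most $q^2$. Comparing relative entropy with Hellinger distance, the mutual information of this pair is at least $(\sqrt{q/3}-q)^2\geq q/10$.

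Now suppose there is a sequence of examples with $q>0.01$ whose mutual informations tend to zero. Subtract a line from $y$ and rescale $y$, so that the unit ball is a smallest ball of lines with probability at least $0.99$. Let $p(\rho)$ be the probability that $\|\ell\|>\rho$. By \eqref{twoPoints} and Pinsker's inequality, $p(10\rho)\leq3p(\rho)^2+o(1)$. Since $p(1)\leq0.01$, a subsequence converges weakly to a limit with finite second moments. In the limit, $a,b,c$ are pairwise independent and $\ell$ is not constant.

Subtract the mean of $\ell$, and let $s$ be the slope. Since $|y_a-2y_b+y_c|\leq|s|/100$,
\[
\Var y_a+4\Var y_b+\Var y_c\leq10^{-4}\,\mathbb E|s|^2 .
\]
Since $|y_c-y_a-2s|\leq|s|/100$, we also have $\Var y_a+\Var y_c\geq\mathbb E|s|^2$. So $s=0$ and $\Var y_b=0$. Thus $\ell$ is constant, a contradiction.
\end{proof}

\begin{lemma}\label{flatten}
Consider an extremal complex realization of a bad system, in a narrow chart. Then the $x$--coordinates of $B$ have diameter $\gtrsim1$, and so do those of $C$.
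\end{lemma}
\begin{proof}
A \emph{cluster} is a non-empty set of boundedly many triples whose diameter is $\ll$ its distance from the other triples. Singletons are clusters, and any two clusters are nested or disjoint. We first claim that almost every triple lies in only finitely many clusters.

For a cluster $\beta$, let $J(\beta)=\mathbf I(a;b)+\mathbf I(b;c)+\mathbf I(a;c)$, where $(a,b,c)$ is uniform in $\beta$. Suppose $|\beta|>1$. Subtract one of its lines from $y$, divide $y$ by its diameter, and denote standard parts by a bar. Two triples of $\beta$ have the same standard line exactly when they lie in the same maximal proper subcluster. Let $\beta'$ be the one containing the random triple. Since $a,b$ determine the triple,
\[
\mathbf I(a;b)-\mathbf I(a;b\mid\beta')=\mathbf I(a;\beta')+\mathbf I(b;\beta')-\mathbf H(\beta')\geq\mathbf I(\bar a;\beta')+\mathbf I(\bar b;\beta')-\mathbf H(\beta').
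\]
Resample $\bar a,\bar b,\bar c$ so that they are conditionally independent given $\beta'$. The right side then equals $\mathbf I(\bar a;\bar b)$, because $\bar a,\bar b$ determine $\beta'$. Adding the three such inequalities and using Lemma \ref{loss}, we get
\begin{equation}\label{drop}
J(\beta)-\mathbb E J(\beta')\gtrsim1-\max|\beta'|/|\beta|\gtrsim\mathbb E\big(1-|\beta'|/|\beta|\big).
\end{equation}

Fix a standard $M$. The clusters that are maximal among those of size at most $M$ partition $E$. (Up to a null set this is an ultralimit of partitions, since we may replace $\ll$ in the definition by a sufficiently small unbounded factor.) By \eqref{twoPoints}, two disjoint clusters cannot both use the same two vertices from different classes. So if $\beta$ uses the vertices $A_\beta,B_\beta,C_\beta$, then $\sum|A_\beta||B_\beta|\leq n^2$ over the partition. Also $\mathbf I(a;b)\leq\log(|A_\beta||B_\beta|/|\beta|)$. By Jensen's inequality, the mean of $J(\beta)$, weighted by $|\beta|$, is at most $3\log(n^2/|E|)$.

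Let $\beta_0\subset\beta_1\subset\cdots$ be the clusters containing a given triple. Iterating \eqref{drop} and letting $M\to\infty$, we see that $\sum_i(1-|\beta_{i-1}|/|\beta_i|)$ has finite mean. When this sum is finite the sizes $|\beta_i|$ do not tend to infinity, so the chain is finite. This proves the claim.

Hence there are a standard $M_1$ and a thick set $G$ whose triples lie in no cluster of size more than $M_1$. Let $\tau$ be a center of $G$, and let $M$ be large and standard. Subtract $\tau$ from $y$, divide $y$ by $r_M(\tau)$, and take standard parts of the system $G_M(\tau)$. The triples infinitesimally close to a given one form a cluster, so each standard line comes from at most $M_1$ triples. Keep one triple for each line, and then make all degrees $\gtrsim\sqrt M$. Each standard point is used by $O(\sqrt M)$ triples, so it comes from $O(1)$ vertices; keep one of these at random.

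We obtain standard grid-free systems with $\gtrsim M$ triples and $O(\sqrt M)$ vertices, with constants independent of $M$. They are realized over $\CC$, and the realizations are extremal, since standard parts preserve collinearity. If the $x$--coordinates of $B$ or $C$ had diameter $\ll1$, then that class would now lie on a vertical line. The ultralimit as $M\to\infty$ would contradict \eqref{extremal}.
\end{proof}

\begin{corollary}\label{noDegen}
In an extremal complex realization of a bad system, the following hold, and they also hold with $B$ and $C$ exchanged.
\begin{enumerate}
\item[(i)] There is no chart in which $\max_B|x_b|\ll\min_C|x_c|$.
\item[(ii)] $B$ is not contained in a curve of bounded degree.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) In such a chart, $|x_b-x_{b'}||x_c-x_{c'}|\ll|x_b-x_c||x_{b'}-x_{c'}|$ for all $b,b',c,c'$. This condition is invariant under M\"obius maps. So in the narrow chart given by Lemma \ref{separate}, the $x$--coordinates of $B$ or of $C$ have diameter $\ll1$. This contradicts Lemma \ref{flatten}.

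(ii) By Lemma \ref{separate} we may assume that the chart is narrow. Subtract a regular triple $\tau$ from $y$, and write the curve as $\sum_jq_j(x)y^j=0$. If $x_b$ is not infinitesimally close to a root of a non-zero $q_j$, then each $|q_j(x_b)|$ is comparable to the largest coefficient of $q_j$. In that case either $y_b=0$, or two terms of the equation are comparable, so that $|y_b|\sim\rho_i$ for one of boundedly many fixed numbers $\rho_i$.

As $\rho$ increases, $N(\tau,\rho)$ grows from $O(1)$ to $n$, changing by a bounded factor when $\rho$ doubles. So we can choose $\rho$ such that $N(\tau,\rho)$ is unbounded and is comparable to none of the $N(\tau,\rho_i)$. Then almost no vertex of this strip has $y_b=0$ or $|y_b|\sim\rho_i$. Hence a positive proportion of the dense system $E(\tau,\rho)$ has $x_b$ infinitesimally close to a single root. This contradicts Lemma \ref{flatten}.
\end{proof}

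\section{Proof of Lemma \ref{mainLem}, Step 2: Rigidity}

\begin{lemma}\label{rigid}
Let $F$ be the function field of a smooth projective complex curve, and let $H$ be a bad system with an extremal realization over $F$. Then a positive proportion of the triples form a system whose holonomies are constant.
\end{lemma}
The curve is an ultralimit, so its genus $g$ may be unbounded. None of the estimates below depend on $g$.

\begin{proof}
\emph{Preparing the system.} Let $\gamma>0$ be small and standard. Choose a subsystem that maximizes $\Psi/|B\cup C|^{3/2}$, where $\Psi=|E|-\gamma n|A|$ and $n$ keeps its original value. Since $\Psi\leq|B\cup C|^2$, we have $|B\cup C|\gtrsim n$ and $\Psi\gtrsim n^2$, uniformly in $\gamma$.

Comparing with the deletion of one vertex shows that degrees are at least $\gamma n$ in $A$, and at least $c_0n$ in $B\cup C$, where $c_0$ is independent of $\gamma$. Suppose $B\cup C$ is split in proportions $\alpha,1-\alpha$. Comparing with the two parts shows that at least $(1-\alpha^{3/2}-(1-\alpha)^{3/2})\Psi-\gamma n^2$ triples have $b$ and $c$ in different parts. Use this bound if both parts have at least $c_0n/4$ vertices, and use the degree bound otherwise. We conclude that
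\begin{equation}\label{connected}
\begin{gathered}
\text{all degrees are $\gtrsim n$, and every partition of $B\cup C$ into}\\
\text{two parts of size $\gtrsim n$ is crossed by $\gtrsim n^2$ triples.}
\end{gathered}
\end{equation}

An \emph{$\epsilon$--trimming} is a subsystem in which at most $\epsilon n$ vertices are removed and every other vertex loses at most $\epsilon n$ triples. For small $\epsilon$, the same argument gives \eqref{connected} for every $\epsilon$--trimming. By Lemma \ref{rank}, the largest value of $\dim U(H')$ over $\epsilon$--trimmings $H'$ is bounded. It is monotone in $\epsilon$, so it is constant for small standard $\epsilon>0$.

Fix a small such $\epsilon$, replace $H$ by an $\epsilon$--trimming that attains this value, and put $U=U(H)$. If $H'$ is an $\epsilon$--trimming of the new $H$, then each removed vertex lies in $\gtrsim n$ triples with two retained vertices. So $U(H')\to U$ is surjective, and by maximality it is an isomorphism.

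\medskip
\emph{Defects.} A \emph{gauge} assigns to each vertex a line bundle $L_p$, given as a subsheaf of the constant sheaf $Fu_p\subset U$. For a triple $\tau$, let $\cR_\tau$ be the kernel of $L_a\oplus L_b\oplus L_c\to U$. Its image in $L_p$ is $L_p(-D_{\tau,p})$, where the three effective divisors $D_{\tau,p}$ have no common point. The \emph{defect} of $\tau$ is the sum of their degrees.

Choose a gauge that minimizes the average defect, and let $e$ be this minimum. Replacing $L_p$ by $L_p(-v)$ lowers the defect of $\tau\ni p$ by one if $v\in D_{\tau,p}$, and raises it by two otherwise. So each point $v$ of the curve lies in $D_{\tau,p}$ for at most $2/3$ of the triples through $p$.

The holonomy of a cycle of triples with defect zero is an automorphism of a line bundle, and hence constant. So we are done if $e\ll1$. We assume that $e\gtrsim1$ and derive a contradiction.

By Markov's inequality there is an $\epsilon$--trimming $H'$ in which all defects are $O(e)$: delete the triples of much larger defect, and the vertices lying in more than $\epsilon n/2$ of them. In $H'$ the fraction $2/3$ becomes at most $3/4$. By \eqref{connected}, $H'$ is connected and has bounded diameter. So after twisting the whole gauge by a divisor, we have $|\deg L_p|\lesssim e$ on $H'$. Let $\cE\subset U$ be the vector bundle $\sum_{p\in H'}L_p$.

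\medskip
\emph{The degree of $\cE$ is $O(e)$.} Here all vertices and triples belong to $H'$. Let $\cN$ be a general line bundle of degree $g+\lceil C_0e\rceil$, with $C_0$ large and standard. A general line bundle of degree at least $g-1$ has $H^1=0$. So $H^1(L_p(-D)\otimes\cN)=0$ whenever $0\leq D\leq D_{\tau,p}+D_{\tau',p}$, and $W_p=H^0(L_p\otimes\cN)$ has dimension $O(e)$. Let $V$ be the cokernel of
\[
\bigoplus_\tau H^0(\cR_\tau\otimes\cN)\longrightarrow\bigoplus_pW_p .
\]

We check the hypothesis of Lemma \ref{rank} for the images of the $W_p$ in $V$. Fix a quotient of $V$ and a vertex $p$, and regard the dual of $\bar W_p$ as a subspace $Z\subset W_p^*$. Let $Z(D)$ consist of the functionals in $Z$ that vanish on $H^0(L_p(-D)\otimes\cN)$. The relations coming from $\tau=\{p,q,s\}$ show that
\[
\dim\big(\bar W_p\cap(\bar W_q+\bar W_s)\big)\geq\dim Z-\dim Z(D_{\tau,p}).
\]
Let $D,D'$ be the divisors of two independent random triples through $p$, and let $z=\mathbb E\dim Z(D)$. The vanishing of $H^1$ gives $Z(D)\cap Z(D')=Z(\min(D,D'))$. It also shows that each element of $Z(D)$ is a unique combination of the $\deg D$ Taylor coefficients along $D$.

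Given $D$, select $\dim Z(D)$ of these coordinates that determine an element of $Z(D)$. Then $\dim Z(\min(D,D'))$ is at most the number of selected coordinates located at points of $D'$. Its mean is therefore at most $\frac34z$. Hence $2z\leq\dim Z+\frac34z$, that is, $z\leq\frac45\dim Z$. So Lemma \ref{rank} applies with $k\gtrsim n$, and $\dim V\lesssim e$.

Let $\mathcal I$ and $\mathcal Q$ be the image and cokernel of $\bigoplus\cR_\tau\to\bigoplus L_p$. Then $H^1(\mathcal I\otimes\cN)=0$, so $H^0(\mathcal Q\otimes\cN)$ is a quotient of $V$. Since $U(H')=U$, the bundle $\cE$ is $\mathcal Q$ modulo torsion. By Riemann--Roch,
\[
\deg\cE\leq\chi(\cE\otimes\cN)\leq\chi(\mathcal Q\otimes\cN)\leq\dim V\lesssim e .
\]

Every quotient of $\cE$ has degree at least $-O(e)$, because $\cE$ is generated by the $L_p$. So every subsheaf has degree at most $O(e)$. For each vertex of $H$ put $L_p'=\cE\cap Fu_p$. If $p\in H'$, then $L_p'\supset L_p$. Otherwise $L_p'$ is the intersection of two rank two subbundles, each spanned by two vertices of $H'$. Each of these has degree at least $-O(e)$, and their sum has degree at most $O(e)$. So for some standard $C_1$,
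\begin{equation}\label{slopes}
\text{all subsheaves of $\cE$ have slope at most $C_1e$,}\qquad\deg L_p'\geq-C_1e\quad\text{for all }p\in H.
\end{equation}

\emph{Collisions.} For a point $v$ of the curve and $j\geq1$, call two vertices equivalent if their lines $L_p'\subset\cE$ agree to order $j$ at $v$. A \emph{collision} is an equivalence class $X$ with at least two elements, counted once for each $(v,j)$. The number of collisions containing two given vertices $p,q$ is the number of zeros of $L_p'\otimes L_q'\to\bigwedge^2\cE$. By \eqref{slopes} this is $O(e)$.

In the gauge $(L_p')$, if $D_{\tau,a}$ has multiplicity $j$ at $v$, then $b$ and $c$ agree to order $j$ at $v$; the same holds for the other vertices of $\tau$. This gauge has average defect at least $e$. Hence
\begin{equation}\label{collisions}
\sum_X|X|^2\lesssim en^2,\qquad\sum_X|X\cap(B\cup C)|\,(|X|-1)\gtrsim en^2 .
\end{equation}

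We claim that $|X\cap(B\cup C)|\ll n$ for every collision. It is enough to consider $j=1$. Suppose first that $X$ contains all but $o(n)$ vertices of $B\cup C$. Each $p\in H'$ lies in $\gtrsim n$ triples $\{p,q,s\}$ of $H'$ with $v\notin D_{\tau,p}$, and for these $L_p\subset L_q+L_s$ near $v$. Apply this first to $p\in A$ and then to the other vertices. It shows that every $L_p$ maps into the same line in the fiber of $\cE$ at $v$. This is impossible, since the $L_p$ generate $\cE$.

So if the claim fails, then by \eqref{connected} there are $\gtrsim n^2$ triples with, say, $b\in X$ and $c\notin X$. Choose local sections $\chi_1,\chi_2$ of $\cE^\vee$ such that, in the fiber at $v$, $\chi_1$ vanishes at no vertex and $\chi_2$ vanishes exactly at the vertices of $X$. Let $\chi_3\in U^*$ be the equation of a line in the original plane, containing $A$ if $A$ is collinear. The allowed pairs $(\chi_1,\chi_2)$ are Zariski dense in $U^*\times U^*$. So we can arrange that $x=\chi_2/\chi_1$, $y=\chi_3/\chi_1$ is a chart of an extremal realization. Specializing at a point close enough to $v$ contradicts Corollary \ref{noDegen}(i). This proves the claim.

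\medskip
\emph{Degree reduction.} Let $t$ be standard. By \eqref{collisions} there are $O(t^2e)$ collisions with $|X|>n/t$, and by the claim they contribute $o(en^2)$ to the second sum. Let $Q$ be a random set of $t$ vertices. Let $z_p$ be the number of collisions that contain $p$ and a vertex of $Q\setminus\{p\}$. If $p\in X$ and $|X|\leq n/t$, then $X$ is counted in $z_p$ with probability $\gtrsim t(|X|-1)/n$. So the mean of $z_p$ over $Q$ and $p\in B\cup C$ is $\gtrsim te$, while $z_p\lesssim te$ always. We can therefore fix $Q$ and a set $P\subset(B\cup C)\setminus Q$ of size $\gtrsim n$ on which $z_p\geq c_1te$. Here $c_1>0$ is standard and independent of $t$.

Let $D$ be a large standard integer, and take $t=\lceil4C_1D/c_1\rceil$. Let $\mathcal S$ be the image of the evaluation map
\[
\operatorname{Sym}^D\cE^\vee\longrightarrow\bigoplus_{p\in Q\cup P}(L_p')^{-D},
\]
and let $h$ be its rank. In characteristic zero, the least slope of a quotient of $\operatorname{Sym}^D\cE^\vee$ is $D$ times that of $\cE^\vee$ \cite[\S6.4]{Laz}. So \eqref{slopes} gives $\deg\mathcal S\geq-C_1Deh$.

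Filter $\mathcal S$ by requiring vanishing at the points of $Q$, one at a time, and then at those of $P$. There are $h$ non-zero graded pieces. Each embeds in some $(L_p')^{-D}$, and so has degree at most $C_1De$. A form that vanishes on $Q$ vanishes along the $z_p$ collisions when it is evaluated at $p$. So the pieces coming from $P$ have degree at most $C_1De-z_p\leq-3C_1De$. It follows that $-h\leq t-3(h-t)$, so $h\leq2t$.

For large $D$ we have $\binom{D+2}2>2t$. Hence some non-zero form of degree $D$ in the three original coordinates vanishes on $P$. The vertices of $P$ have degree $\gtrsim n$, so a generic specialization contradicts Corollary \ref{noDegen}(ii).
\end{proof}

\begin{corollary}\label{algebraic}
For every standard $\delta>0$ there is a standard $\delta'>0$ with the following property. Let $H$ be a standard grid-free system with $n\geq1/\delta'$ vertices and at least $\delta n^2$ triples. Suppose it has an extremal realization over a field containing $\Qbar$. Then at least $\delta'n^2$ of its triples form a system whose holonomies lie in $\Qbar$.
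\end{corollary}
\begin{proof}
The coordinates generate the function field of a variety over $\Qbar$, which we may assume is not a point. Restrict to a complex curve in this variety over which we still have a realization, and on which the finitely many transcendental holonomies remain non-constant. If no $\delta'$ worked, then an ultralimit of counterexamples would contradict Lemma \ref{rigid}.
\end{proof}

\section{Proof of Lemma \ref{mainLem}, Step 3: Arithmetic structure}
Suppose Lemma \ref{mainLem} is false. By Lemma \ref{separate} we can fix a bad system with an extremal complex realization in a narrow chart. We use the notation of Section \ref{strips} for this system.

\subsection{Bounded cells have finitely many shapes}

\begin{lemma}\label{shapes}
There are a thick set $G$, a vector space $U$ of bounded dimension $R$, and vectors $u_p\in U$ with the following properties. The vectors satisfy the relations of $G$, and map linearly to the original vectors in $\CC^3$. Moreover:
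\begin{enumerate}
\item[(a)] For every standard $M$ there is a standard finite set $\Phi\subset\Qbar^R$ such that, for each $\tau\in G$, the vertices of $G_M(\tau)$ have homogeneous coordinates in $\Phi$ with respect to some basis of $U$.
\item[(b)] Let $\eta>0$ be standard, and let $M$ be standard and sufficiently large. Then for each $\tau\in G$ and each proper subspace $W\subset U$, at most $\eta M$ triples of $G_M(\tau)$ have $u_b\in W$ or $u_c\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Qbar$ is countable, there are standard finite sets $\Theta_M\subset\Qbar$ and a thick set $G^1$ such that, for $\tau\in G^1$ and standard $M$, every holonomy of $E_M(\tau)$ that lies in $\Qbar$ lies in $\Theta_M$. Let $\tau_0$ be a center of $G^1$, and apply Corollary \ref{algebraic} to $G^1_{M'}(\tau_0)$ for large standard $M'$. We get a subset $G^2$ with $|G^2|\gtrsim M'$, uniformly in $M'$, such that
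\[
\text{all holonomies of $G^2_M(\tau)$ lie in $\Theta_M$, for all $\tau\in G^2$ and $M\leq M'$.}
\]
By saturation there is such a set $G^2$ for some unbounded $M'$. It is thick.

For $\tau\in G^2$ and $M\leq M'$, let $d(\tau,M,M')$ be the dimension of the span of the vertices of $G^2_M(\tau)$ in $U(G^2_{M'}(\tau))$. This is non-increasing in $M'$. So for standard $M$ it is eventually constant as $M'$ runs through the standard integers. By countable additivity and saturation, there are a thick $G^3\subset G^2$, a standard function $f$, and an unbounded $\omega$ such that
\[
d(\tau,M,f(M))=d(\tau,M,\omega)\quad\text{for all $\tau\in G^3$ and standard $M$.}
\]

Take a center $\tau_1$ of $G^3$. Choose $\rho$ so that $T(\tau_1,\rho)\ll\omega$ and $G^4=G^3(\tau_1,\rho)$ is thick. Let $U'=U(G^2(\tau_1,2\rho))$. For $\tau\in G^4$ and standard $M$, regularity gives
\[
E_{f(M)}(\tau)\subset E(\tau_1,2\rho)\subset E_\omega(\tau).
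\]
So the span of the vertices of $G^2_M(\tau)$ in $U(G^2_{f(M)}(\tau))$ maps injectively to $U'$. After rescaling, the relations of $G^2_{f(M)}(\tau)$ have coefficients in $\Qbar$. Hence the vertices of $G^2_M(\tau)$ have algebraic homogeneous coordinates in some basis of their span in $U'$.

Among the thick sets $G\subset G^4$, choose one that minimizes $\dim U_B+\dim U_C$. Here $U_B,U_C\subset U'$ are the spans of its $B$--vertices and its $C$--vertices. The minimum is bounded, by Lemma \ref{rank} applied to a subsystem with large degrees.

We claim that $U_B=U_C$. Suppose for instance that $U_C\not\subset U_B$. By minimality almost every triple of $G$ has $u_c\notin U_B$; keep these triples. Choose a functional $\chi_1$ that vanishes on $U_B$ and at none of these $u_c$. If $A$ is collinear, let $\chi_2$ be the equation of its line, and discard the at most one triple on that line. Otherwise let $\chi_2$ be generic. Then $\chi_1,\chi_2$ are independent on the span of every triple. So for generic $\chi_3$, the map $(\chi_1:\chi_2:\chi_3)$ is an extremal realization in which $B$ is collinear. This contradicts \eqref{extremal}.

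Put $U=U_B=U_C$, which also contains the $A$--vertices of $G$. Each $\tau\in G$ satisfies (a) for one of countably many sets $\Phi$, so by saturation a single $\Phi$ works for all $\tau$. If (b) failed for arbitrarily large standard $M$, then it would fail for an unbounded $M$. This would give a thick subset of $G$ contradicting minimality.
\end{proof}

\subsection{Passing from bounded cells to a large cell}
Fix $G$ as in Lemma \ref{shapes}. Given $M$ and $\eta$, put $Y(\tau)=G(\tau,3r_M(\tau))$ for $\tau\in G$. Let $L$ be a set of vertices. We say that $\tau$ is \emph{inside} $L$ if all but $\eta M$ triples of $Y(\tau)$ have $b,c\in L$. We say that $\tau$ is \emph{outside} $L$ if all but $\eta M$ of them have $b,c\notin L$.

\begin{lemma}\label{propagate}
There are a thick $G'\subset G$ and a standard $\eta>0$ such that the following holds for all large standard $M$. We have $|Y(\tau)|>2\eta M$ for $\tau\in G'$. Furthermore, if every triple of $G$ is inside or outside a set $L$, then the triples of $G'$ are all inside $L$ or all outside $L$.
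\end{lemma}
\begin{proof}
Let $\epsilon>0$ be small and standard. The implicit constants in this proof do not depend on $\epsilon,M_0,\eta,M$.

For vertices $b,c$ of $G$, let $w(b,c)$ be the least $M'$ such that both are vertices of $G_{M'}(\sigma)$ for some $\sigma\in G$. There are $O(|G|)$ pairs $(b,c)$, and the measure of $\{w\leq M'\}$ converges as the standard integer $M'$ grows. So there are a standard $M_0$ and an unbounded $\omega$ such that at most $\epsilon|G|$ pairs satisfy $M_0<w\leq\omega$. Call these pairs \emph{distant}. We may assume that $\omega$ is small enough for \eqref{center}.

Apply the maximal inequality to $G$ and the lines through distant pairs. We get a set $G^*$ of centers of $G$, with $|G^*|\geq|G|/2$, such that for $\tau\in G^*$ and all $\rho$, the vertices of $G(\tau,\rho)$ include $O(\epsilon T(\tau,\rho))$ distant pairs. Choose a center $\tau_0$ of $G^*$, and choose $\rho_0$ so that $T(\tau_0,\rho_0)\ll\omega$ and $G'=G^*(\tau_0,\rho_0)$ is thick. Put $\eta=\epsilon/M_0$ and let $M\geq M_0$. The bound on $|Y(\tau)|$ follows from \eqref{center}.

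Let $\tau\in G^*$, and suppose that $T=T(\tau,\rho)$ lies between $M$ and $\omega$. Let $B_\rho,C_\rho$ be the $B$-- and $C$--vertices of $G(\tau,\rho)$; each of these sets has size $\sim\sqrt T$. Call a pair in $B_\rho\times C_\rho$ \emph{mixed} if exactly one of its vertices is in $L$. We claim that there are $O(\epsilon T)$ mixed pairs.

Every such pair has $w\leq T\leq\omega$, so we need only count those with $w\leq M_0$. For each of them choose $\sigma$ as in the definition of $w$. By \eqref{twoPoints}, $\|\sigma-\tau\|\leq10\rho+10r_M(\sigma)$. Let $r$ be the largest of $\rho$ and these radii $r_M(\sigma)$. If $r=r_M(\sigma)$, then $T(\tau,r)\leq T(\sigma,21r)\lesssim M$. So in either case all the cells $E_M(\sigma)$ lie in $E(\tau,21r)$, which has $O(T)$ triples.

Select disjoint balls greedily from those defining these cells, in order of decreasing radius. We get $O(T/M)$ triples $\sigma_i$ such that each $G_{M_0}(\sigma)$ lies in some $Y(\sigma_i)$. Each $\sigma_i$ is inside or outside $L$, so the sets $Y(\sigma_i)$ have $O(\eta T)$ exceptional triples in total. A mixed pair with $w\leq M_0$ comes from two triples of some $G_{M_0}(\sigma)$, and one of the two must be exceptional. A given triple shares a cell $E_{M_0}(\sigma)$ with $O(M_0)$ triples, as we see by tripling the radius of the largest such cell. So there are $O(\eta M_0T)=O(\epsilon T)$ of these pairs. This proves the claim.

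It follows that $L$ contains either all but an $O(\epsilon)$ fraction of both $B_\rho$ and $C_\rho$, or only an $O(\epsilon)$ fraction of both. Since $B_\rho$ is a positive proportion of $B_{2\rho}$, the same alternative holds for every $\rho$ in our range. At $\rho=3r_M(\tau)$ it determines whether $\tau$ is inside or outside $L$, because each vertex lies in $O(\sqrt M)$ triples of $Y(\tau)$. Finally, if $\tau\in G'$ then $G(\tau,2\rho_0)$ contains $G(\tau_0,\rho_0)$ and has comparable size. So $\tau$ and $\tau_0$ satisfy the same alternative.
\end{proof}

\subsection{Conclusion of the proof}
Take $G'$ and $\eta$ from Lemma \ref{propagate}. Each $Y(\tau)$ lies in a cell of size $O(M)$ about $\tau$. So by Lemma \ref{shapes}(b) we can fix a large standard $M$ such that
\begin{equation}\label{generic}
\text{at most $\eta M/R$ triples of $Y(\tau)$ have $b$ or $c$ in any given proper subspace of $U$.}
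\end{equation}
By Lemma \ref{shapes}(a), there are a standard finite set $\Phi$ and isomorphisms $g_\tau\colon\CC^R\to U$ such that the vertices of $Y(\tau)$ are represented by vectors in $g_\tau\Phi$.

Choose a standard number field $K$ with $\Phi\subset K^R$. Choose a standard finite set $S$ of places, including the infinite ones, such that $\mathcal O_S$ is a principal ideal domain and every non-zero minor formed from vectors of $\Phi$ is an $S$--unit. Below, elements and primes of $K$ are again ultralimits. Fix $\tau_0\in G'$, and use $g_{\tau_0}$ to identify $U$ with $\CC^R$.

\medskip
\emph{The cells have a common field of definition.} Let $L$ be the set of $K$--rational vertices. Suppose $\tau\in G$ is not outside $L$. By \eqref{generic}, $L$ then contains $R+1$ vertices of $Y(\tau)$ in linearly general position. So a scalar multiple of $g_\tau$ has entries in $K$, and $\tau$ is inside $L$. Call such $\tau$ \emph{rational}, and rescale $g_\tau$ accordingly. Since $\tau_0$ is inside $L$, Lemma \ref{propagate} shows that every $\tau\in G'$ is rational.

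\medskip
\emph{The cells have a common lattice.} Let $\mathfrak p\notin S$ be a prime. For each rational $\tau$, scale $g_\tau$ so that it is integral at $\mathfrak p$ and has non-zero reduction $\bar g_\tau$. Suppose that $\bar g_{\tau_1}$ is singular for some $\tau_1\in G'$, and let $W$ be its image. Now let $L$ be the set of $K$--rational vertices whose reduction lies in $W$.

Reduction preserves linear independence in $\Phi$. So \eqref{generic} also applies to the vertices whose coordinate vectors in $\Phi$ reduce into a given proper subspace. Let $\tau$ be rational. If $\bar g_\tau$ has image in $W$, then $L$ contains all vertices of $Y(\tau)$ whose coordinates reduce outside $\ker\bar g_\tau$, so $\tau$ is inside $L$. Otherwise $\bar g_\tau^{-1}(W)$ is a proper subspace, so $\tau$ is outside $L$. Triples that are not rational are outside $L$ as well. But $\tau_1$ is inside and $\tau_0$ is outside, which contradicts Lemma \ref{propagate}.

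So for $\tau\in G'$ the matrix $g_\tau$ is invertible, up to a scalar, at every prime outside $S$. Since $\mathcal O_S$ is principal, we may take $g_\tau\in\mathrm{GL}_R(\mathcal O_S)$. Represent each vertex of $G'$ by a primitive vector $u_p\in\mathcal O_S^R$. The vectors of $\Phi$ are primitive, and the coefficients of a relation among three of them are $2\times2$ minors. Hence every triple of $G'$ satisfies
\[
\alpha u_a+\beta u_b+\gamma u_c=0\qquad\text{with $S$--units }\alpha,\beta,\gamma .
\]
A generic linear map to $K^3$ gives a realization of $G'$ with the same relations.

\medskip
\emph{The coefficients take finitely many values.} Apply Lemma \ref{separate} over the completion $K_v$ for each $v\in S$ in turn. In a chart given by that lemma, the relation among the vectors $(1,x_p,y_p)$ has coefficients $x_b-x_c$, $x_c-x_a$, $x_a-x_b$, each of size $\sim1$. So we obtain a dense subsystem, and positive numbers $t_{p,v}$, such that on every triple
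\[
|\alpha|_v\,t_{a,v}\sim|\beta|_v\,t_{b,v}\sim|\gamma|_v\,t_{c,v}\qquad(v\in S).
\]
Here the absolute values are normalized for the product formula.

That formula shows that $\prod_vt_{p,v}$ is comparable for the three vertices of a triple. So after dividing each vector $(t_{p,v})_v$ by its geometric mean, we may assume that $\prod_vt_{p,v}=1$. By Dirichlet's $S$--unit theorem, we can then multiply each $u_p$ by an $S$--unit so that all $t_{p,v}\sim1$. Now $\alpha/\gamma$ and $\beta/\gamma$ are $S$--units of bounded height, so they lie in a standard finite set.

Thus $(\alpha:\beta:\gamma)$ is constant on a positive proportion of the triples. After rescaling the three classes, these triples satisfy $u_a+u_b+u_c=0$. By Lemma \ref{additive} they contain a grid. This contradiction proves Lemma \ref{mainLem}, and with it Theorem \ref{mainThm}. \qed

\end{document}
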